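# The dynamical exponent of the critical Fredrickson–Andersen model on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the kinetically constrained spin model on the rooted $k$-ary tree in which a spin is resampled only when all its children are empty. Cancrini, Martinelli, Roberto and Toninelli proved that its critical relaxation time at depth $L$ lies between $L^2$ and some power of $L$, and asked for the exact exponent. We prove that, for every $k\ge2$, it is of order $L^{z}$. Here $z=1/a=2.5299\ldots$, where $\Gamma(1-a)^2/\Gamma(1-2a)=1/2$. We also determine, up to constant factors, the near-critical relaxation time, the mixing time and the autocorrelation function. For the unoriented model we prove the persistence law $t^{-2a}$ predicted by Perrupato and Rizzo.

## 1. Introduction

Fix $k\ge2$. Let $\mathbb T_L$ be the rooted $k$-ary tree of depth $L\in\{0,1,\dots,\infty\}$, with root $o$. Let $\mu$ be the product Bernoulli($p$) measure on $\{0,1\}^{\mathbb T_L}$, and put $q=1-p$. A vertex $x$ is *occupied* if $\eta_x=1$ and *empty* otherwise. Let $\chi_x$ be the indicator that all children of $x$ are empty, with $\chi_x\equiv1$ at leaves.

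In the oriented Fredrickson–Andersen model OFA-$k$f, each vertex with $\chi_x=1$ is resampled from Bernoulli($p$) at rate one. Its generator $-H$ and Dirichlet form $\mathcal D$ are given by
$$
Hf=\sum_x\chi_x\,(f-\mu_xf),\qquad \mathcal D(f)=\langle f,Hf\rangle=\sum_x\mu(\chi_x\operatorname{Var}_xf).
$$
Here $\mu_x$ and $\operatorname{Var}_x$ act on the spin at $x$. Inner products and unlabelled norms are those of $L^2(\mu)$.

We study three quantities.

- The relaxation time $T_{\rm rel}(\mathbb T_L)=\sup_f\operatorname{Var}(f)/\mathcal D(f)$.
- The root autocorrelation $A_L(t)=\langle\zeta,e^{-tH}\zeta\rangle$, where $\zeta=(\eta_o-p)/\sqrt{pq}$.
- For finite $L$, the mixing times $T_r(\mathbb T_L)=\inf\{t:\max_\eta\|h^\eta_t-1\|_{L^r(\mu)}\le1/4\}$, $r=1,2$. Here $h_t^\eta$ is the density with respect to $\mu$ of the law at time $t$ started from $\eta$.

### Previous results

Martinelli and Toninelli [2] proved that the ergodicity threshold is $p_c=1/k$, and that $T_{\rm rel}(\mathbb T_\infty)<\infty$ for $p<p_c$. Cancrini, Martinelli, Roberto and Toninelli [1, Theorems 1–3] proved that, for some unspecified $\beta,\beta'\ge0$,
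$$
cL^2\le T_{\rm rel}(\mathbb T_L)\le CL^{2+\beta},\qquad cL^3\le T_1(\mathbb T_L)\le CL^{3+\beta}\qquad(p=p_c),
$$
$$
c(p_c-p)^{-2}\le T_{\rm rel}(\mathbb T_\infty)\le C(p_c-p)^{-2-\beta'}\qquad(p<p_c).
$$
To my knowledge these are the best rigorous bounds to date. Section 5(i) of [1] asks for the exact exponents, and whether the lower bounds are sharp.

Perrupato and Rizzo [3] studied the unoriented model on the Bethe lattice non-rigorously. By neglecting terms observed numerically to be small, they obtained an equation of mode-coupling theory (see [5]). For the continuous transition they predicted that the persistence decays like $t^{-2a}$, where
$$
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac12,\qquad a=0.39526\ldots\in(0,\tfrac12).\tag{1.1}
$$

### New results

Put
$$
z=1/a=2.5299\ldots,\qquad \varepsilon=1-kp,\qquad N=\min\{L+1,\ 1/\varepsilon\}.
$$
Throughout, $p\in[\frac1{2k},\frac1k]$. Constants $c,C>0$, including those implicit in $\asymp$, depend only on $k$.

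**Theorem 1.** *For all $k\ge2$, all $p\in[\frac1{2k},\frac1k]$ and all $0\le L\le\infty$:*

1. $T_{\rm rel}(\mathbb T_L)\asymp N^{z}$.
2. $c(1+t)^{-a}e^{-Ct/N^z}\le A_L(t)\le C(1+t)^{-a}e^{-ct/N^z}$ *for all $t\ge0$.*
3. *If $L<\infty$, then* $T_1(\mathbb T_L)\asymp T_2(\mathbb T_L)\asymp(L+1)N^z$.

At $p_c$ the relaxation time is therefore of order $L^z$ and the mixing time of order $L^{1+z}$. As $p\uparrow p_c$, we have $T_{\rm rel}(\mathbb T_\infty)\asymp(p_c-p)^{-z}$. This solves the problem in [1, Section 5(i)] and shows that none of the three lower bounds above is sharp.

The unoriented model FA-$k$f lives on the infinite $(k+1)$-regular tree. A vertex is resampled at rate one when at least $k$ of its neighbours are empty.

**Theorem 2.** *For $p\in[\frac1{2k},\frac1k)$, the relaxation time of FA-$k$f is $\asymp(p_c-p)^{-z}$. At $p=p_c$, in the stationary process, the probability $P(t)$ that a given vertex stays occupied throughout $[0,t]$ satisfies $P(t)\asymp(1+t)^{-2a}$.*

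The models with a discontinuous transition in [1, Section 5(ii)] are not treated here.

### Method

We bound resolvents from both sides by variational principles.

For the lower bound we restrict $\mathcal D$ to all functions of the occupied cluster of the root; [1] used the size of this cluster as a test function. The restricted problem satisfies an exact recursion in the depth. For the upper bound we build trial densities supported on $\{\eta_o=0\}$ and prove a recursive inequality for their autocorrelations.

At criticality, the leading increment in both recursions is a multiple of $\frac12\widehat{U^2}(s)-s\hat U(s)^2$, where hats denote Laplace transforms. By (1.1), this vanishes for $U(t)=t^{-a}$. We turn this observation into a proof by using rescalings of $(1+t)^{-a}$ as sub- and supersolutions. The use of complete monotonicity in iterations of mode-coupling type goes back to Götze and Sjögren [4].

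We use the standard facts [7] that local functions form a core for the infinite-volume generators and that $A_L(t)\to A_\infty(t)$. A function of the spins in $\mathbb T_L$ has the same Dirichlet form on $\mathbb T_\infty$ as on $\mathbb T_{L+1}$, and this is at most its form on $\mathbb T_L$. Hence $T_{\rm rel}(\mathbb T_\infty)=\sup_LT_{\rm rel}(\mathbb T_L)$. It thus suffices to prove Theorem 1 for finite $L$, and all trees are finite until Section 8.

## 2. Preliminaries

### 2.1 Laplace transforms and the exponent

Write $\hat f(s)=\int_0^\infty e^{-st}f(t)\,dt$, and write $f\preceq g$ if $\hat f(s)\le\hat g(s)$ for all $s>0$. Call $h$ *completely monotone* (CM) if $h(t)=\int e^{-\lambda t}\nu(d\lambda)$ for a finite positive measure $\nu$ on $[0,\infty)$. In that case $\widehat{fh}(s)=\int\hat f(s+\lambda)\,\nu(d\lambda)$, so
$$
f\preceq g\ \text{ and }\ h\text{ CM}\quad\Longrightarrow\quad fh\preceq gh.\tag{2.1}
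$$
Products of CM functions are CM. So if $f\preceq g$ and both are CM, replacing one factor at a time gives $f^j\preceq g^j$ for every $j\ge1$.

For $0<\beta<1/2$, the binomial series and Gauss's summation formula give
$$
\int_0^1\beta x^{-\beta-1}\big((1-x)^{-\beta}-1\big)dx=1-{}_2F_1(\beta,-\beta;1-\beta;1)=1-\frac{\Gamma(1-\beta)^2}{\Gamma(1-2\beta)}.\tag{2.2}
$$
This quantity increases strictly from $0$ to $1$ on $(0,1/2)$, so (1.1) has a unique solution there. Since $\Gamma(2/3)^2/\Gamma(1/3)=0.68\ldots>1/2$, we have
$$
2a<1<3a.
$$

**Lemma 2.1.** *The function $\psi(t)=(1+t)^{-a}$ is CM, and*
$$
\tfrac12\min(1,s^a)\le s\hat\psi(s)\le\min(1,\Gamma(1-a)s^a).\tag{2.3}
$$
*There are absolute constants $0<c_0\le1\le C_0$ such that*
$$
s\hat\psi(s)^2-\tfrac12\widehat{\psi^2}(s)\ge c_0\qquad(0<s\le1),\tag{2.4}
$$
$$
s\hat\psi(s)^2-\tfrac12\widehat{\psi^2}(s)\le C_0,\qquad\widehat{\psi^3}(s)+s^2\hat\psi(s)^3\le C_0\qquad(s>0).\tag{2.5}
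$$

*Proof.* We have $\psi(t)=\Gamma(a)^{-1}\int_0^\infty\lambda^{a-1}e^{-\lambda}e^{-\lambda t}d\lambda$, so $\psi$ is CM. Jensen's inequality gives $s\hat\psi(s)\ge\psi(1/s)$. Together with $\psi\le\min(1,t^{-a})$, this proves (2.3). The second bound in (2.5) follows from (2.3) and $3a>1$.

The left side of (2.4) is the Laplace transform of the continuous function $G=(\psi*\psi)'-\frac12\psi^2$. Differentiating the convolution gives
$$
G(t)=\tfrac12\psi(t)^2-\int_0^t(-\psi'(x))\big(\psi(t-x)-\psi(t)\big)dx.
$$
Put $r=1+t$. The last integral is strictly smaller than
$$
\int_0^rax^{-a-1}\big((r-x)^{-a}-r^{-a}\big)dx=\tfrac12r^{-2a},
$$
where we used (2.2) and (1.1). So $G>0$, and (2.4) holds with $c_0=\min(1,\hat G(1))$.

Finally, (1.1) gives
$$
(\psi*\psi)(t)\le\frac{\Gamma(1-a)^2}{\Gamma(2-2a)}t^{1-2a}=\frac{t^{1-2a}}{2(1-2a)},\qquad\text{while}\qquad\frac12\int_0^t\psi^2=\frac{(1+t)^{1-2a}-1}{2(1-2a)}.
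$$
Hence $\int_0^\infty G\le1/(2-4a)$, which proves the first bound in (2.5). ∎

We fix once and for all
$$
\alpha=\frac{c_0}{30\,C_0},\qquad\sigma=\frac{\alpha}{12k},\qquad\theta=\frac9{10}.
$$
In particular, $(1+\sigma)^k\le1+\frac32k\sigma\le\frac{11}{10}$.

**Lemma 2.2.** *Let $0<\beta<1$ and let $f:[0,\infty)\to[0,1]$ be nonincreasing. Suppose that $\hat f(s)\le Cs^{\beta-1}$ for $0<s\le1$, and that $\hat f(s)\ge cs^{\beta-1}$ for $s_*\le s\le1$. Then $f(t)\le C'(1+t)^{-\beta}$ for all $t$, and $f(t)\ge c't^{-\beta}$ for $1\le t\le c'/s_*$. The constants $c',C'$ depend only on $c,C,\beta$.*

*Proof.* The upper bound follows from $tf(t)\le e\hat f(1/t)$. It implies $\hat f(s)\le C''t^{1-\beta}+f(t)/s$. Take $s=\kappa/t$, with $\kappa\le1$ so small that $C''\le\frac c2\kappa^{\beta-1}$. If $s\in[s_*,1]$, then $f(t)\ge\frac c2s^\beta$. ∎

### 2.2 Dirichlet forms and dual norms

Let $\mathbb F_n$ be the forest of $k$ disjoint copies of $\mathbb T_n$, so that $\mathbb T_{n+1}=\{o\}\cup\mathbb F_n$. We use $\mu,H,\mathcal D$ on forests too, where the components evolve independently. Let $\chi=\chi_o$, the indicator that all $k$ roots of $\mathbb F_n$ are empty.

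Let $|x|$ be the distance from $x$ to the root of its component, and define
$$
\mathcal W(f)=\sum_x\theta^{|x|+1}\mu(\chi_x\operatorname{Var}_xf)\le\mathcal D(f).
$$
By irreducibility, $\mathcal W$ vanishes only on constants.

Every function on $\mathbb T_{n+1}$ can be written uniquely as $f=f_0+\zeta f_1$, with $f_0,f_1$ functions on $\mathbb F_n$. No constraint depends on $\eta_o$, so
$$
\begin{aligned}
Hf&=Hf_0+\zeta\,(H+\chi)f_1,\qquad\operatorname{Var}f=\operatorname{Var}f_0+\|f_1\|^2,\\
\mathcal W(f)&=\theta\big[\mathcal W(f_0)+\mathcal W(f_1)+\mu(\chi f_1^2)\big].
\end{aligned}\tag{2.6}
$$

For $h$ of mean zero, put $\|h\|_*^2=\sup_f\langle h,f\rangle^2/\mathcal W(f)$. Let $h_0,h_1$ have mean zero on $\mathbb F_n$, and let $g=\chi g$. Then (2.6) and Cauchy–Schwarz give
$$
\|h_0+\zeta h_1\|_*^2\le\theta^{-1}\big(\|h_0\|_*^2+\|h_1\|_*^2\big),\qquad\|\zeta g\|_*^2\le\theta^{-1}\|g\|^2.\tag{2.7}
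$$

If $v,w$ have mean one on $\mathbb T_n$, then on $\mathbb F_n$
$$
\|v^{\otimes k}-w^{\otimes k}\|_*^2\le\|v-w\|_*^2\sum_{i=1}^{k}\|v\|^{2(i-1)}\|w\|^{2(k-i)}.\tag{2.8}
$$
To see this, write the difference as $\sum_iv^{\otimes(i-1)}\otimes(v-w)\otimes w^{\otimes(k-i)}$. Let $\mathcal W_i$ be the part of $\mathcal W$ coming from the $i$-th tree. The pairing of the $i$-th term with $f$ is at most $\|v\|^{i-1}\|w\|^{k-i}\|v-w\|_*\mathcal W_i(f)^{1/2}$ in absolute value. Now sum over $i$ and apply Cauchy–Schwarz.

For real $s$, put $\mathcal D_s=\mathcal D+s\operatorname{Var}$. Call $s$ **admissible at depth $n$** if $\mathcal D_s\ge\mathcal W$ on $\mathbb T_n$. Every $s\ge0$ is admissible. If $s=-\gamma<0$ is admissible, then the spectral gap of $\mathbb T_n$ exceeds $\gamma$. In that case $\mathcal D_s\ge\mathcal W$ also holds on $\mathbb F_n$, by the Efron–Stein inequality applied to the $k$ components.

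For admissible $s$ and $h$ of mean zero, define
$$
\|h\|_s^2=\langle h,(H+s)^{-1}h\rangle=\sup_f\frac{\langle h,f\rangle^2}{\mathcal D_s(f)}\le\|h\|_*^2,
$$
where the inverse is taken on functions of mean zero. Define also the positive quadratic form
$$
\mathcal E_s(g)=\|g\|^2+\|g-\mu(g)\|_s^2.
$$
Suppose that $\mu(g)=1$ and $g=\chi'g$ for some indicator $\chi'$. Then $\mu(f)=\langle g,\chi'f\rangle-\langle g-1,f\rangle$, and so
$$
\mu(f)^2\le\mathcal E_s(g)\big(\mathcal D_s(f)+\mu(\chi'f^2)\big).\tag{2.9}
$$

## 3. Trial densities

Let $\rho=(1-\eta_o)/q=1-\sqrt{p/q}\,\zeta$. Let $I$ be the indicator that some root of $\mathbb F_n$ starts a descending path of $\ell$ occupied vertices. A critical Galton–Watson process dies out, so we can fix $\ell=\ell(k)$ such that $\mu(I)\le\sigma$ for all $n$ and all $p\le1/k$. The function $1-I$ is a long-range constraint of the kind introduced in [2].

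Define functions on $\mathbb T_n$ by $b_0=1$, $w_0=v_0=\rho$ and
$$
\begin{aligned}
b_{n+1}&=q+p\,b_n^{\otimes k}-\sqrt{pq}\,\zeta I,\\
w_{n+1}&=\rho\,\big(q+p\,b_n^{\otimes k}\big),\\
v_{n+1}&=\rho\,\big(q+p\,w_n^{\otimes k}\big).
\end{aligned}
$$
They all have mean one, but they need not be nonnegative. Both $v_n$ and $w_n$ vanish when the root is occupied.

The natural recursion would be $v\mapsto\rho(q+pv^{\otimes k})$, but for small $k$ its iterates are unbounded in $L^2$. The auxiliary functions $b_n$ and $w_n$ repair this at bounded cost in $\|\cdot\|_*$.

**Lemma 3.1.** *For all $n$,*
$$
\operatorname{Var}b_n\le\sigma,\qquad\|v_n\|+\|w_n\|\le C,\qquad\|v_n-b_n\|_*+\|v_n^{\otimes k}-w_n^{\otimes k}\|_*\le C.
$$

*Proof.* **Bounds in $L^2$.** If $\operatorname{Var}b_n\le\sigma$, then (2.6) gives
$$
\operatorname{Var}b_{n+1}\le p^2\big((1+\sigma)^k-1\big)+pq\,\mu(I)\le\tfrac34\sigma+\tfrac14\sigma.
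$$
So $\operatorname{Var}b_n\le\sigma$ for all $n$. It follows that $\|w_n\|^2\le(1+\sigma)/q$, and then that $\|v_n\|\le C$.

**A path estimate.** We claim that
$$
\|\zeta(1-I)\|_*\le C.\tag{3.1}
$$
Let $\eta$ be a configuration on $\mathbb F_n$ with $I(\eta)=0$. Join $(0,\eta)$ to $(1,\eta)$ as follows. Empty the occupied clusters of the children of $o$ from the bottom up, flip $o$, and refill the clusters in reverse order.

All these flips are legal and occur at depth at most $\ell$. Hence the path has length at most $C$, and each configuration on it has weight at least $c\mu(\eta)$. Moreover, each transition is used by at most $C$ choices of $\eta$. Since $f_1(\eta)=\sqrt{pq}\,(f(1,\eta)-f(0,\eta))$, Cauchy–Schwarz along the paths gives
$$
\langle\zeta(1-I),f\rangle^2\le\mu\big((1-I)f_1^2\big)\le C\sum_{|x|\le\ell}\mu(\chi_x\operatorname{Var}_xf)\le C\,\mathcal W(f).
$$
This proves (3.1).

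**A contraction.** From the definitions,
$$
w_{n+1}-b_{n+1}=-\sqrt{pq}\,\zeta(1-I)-p\sqrt{p/q}\;\zeta w_n^{\otimes k}+p\sqrt{p/q}\;\zeta\big(w_n^{\otimes k}-b_n^{\otimes k}\big).
$$
The first term is bounded in $\|\cdot\|_*$ by (3.1). The second is bounded by (2.7), because $w_n^{\otimes k}=\chi w_n^{\otimes k}$. By (2.7) and (2.8), the squared norm of the third is at most $\|w_n-b_n\|_*^2$ times
$$
\frac{p^3}{\theta q}(1+\sigma)^{k-1}\sum_{i=0}^{k-1}q^{-i}=\frac{(1+\sigma)^{k-1}}{\theta}\,p^2(q^{-k}-1)\le\frac{11}{10}\cdot\frac{10}9\cdot\frac34=\frac{11}{12}.
$$
Here we used $p\le1/2$ and $q^{-k}\le(1-1/k)^{-k}\le4$. Therefore
$$
\|w_{n+1}-b_{n+1}\|_*\le C+\sqrt{11/12}\;\|w_n-b_n\|_*.
$$
Since $\|w_0-b_0\|_*^2=p/(q\theta)$, we obtain $\|w_n-b_n\|_*\le C$ for all $n$.

Finally, $v_{n+1}-w_{n+1}=p\rho\,(w_n^{\otimes k}-b_n^{\otimes k})$. So (2.7) and (2.8) give $\|v_n-w_n\|_*\le C$. The remaining claims follow from the triangle inequality and (2.8). ∎

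Define the uniformly bounded CM functions
$$
u_n(t)=\langle v_n,e^{-tH}v_n\rangle-1,\qquad U_n=ku_n.
$$
For $s$ admissible at depth $n$ we have $\hat u_n(s)=\|v_n-1\|_s^2$. Since the trees of $\mathbb F_n$ evolve independently,
$$
E_n(s):=\mathcal E_s(v_n^{\otimes k})=\|v_n\|^{2k}+\int_0^\infty e^{-st}\big[(1+u_n(t))^k-1\big]dt.\tag{3.2}
$$

## 4. The recursive inequality

**Proposition 4.1.** *Let $s\in\mathbb R$ be admissible at depth $n$. Put $E=E_n(s)$ and assume $|s|E\le1/10$. Then $s$ is admissible at depth $n+1$, and*
$$
\hat U_{n+1}(s)\le(1-\varepsilon)\Big(E-\frac{q\,sE^2}{1+sE}\Big)+C_1,\tag{4.1}
$$
*where $C_1$ depends only on $k$.*

*Proof.* **Step 1: the density of least energy.** On $\mathbb F_n$, let
$$
Qf=Hf+s(f-\mu(f))+\chi f.
$$
Then $\langle f,Qf\rangle\ge\mathcal W(f)+\mu(\chi f^2)$, so $Q$ is positive definite. Put
$$
\varphi=Q^{-1}1,\qquad M=\mu(\varphi)>0,\qquad g_*=\chi\varphi.
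$$
The equation $Q\varphi=1$ reads $(H+s)(\varphi-M)=1-g_*$. In particular, $\mu(g_*)=1$.

If $h=\chi h$, the bilinear form of $\mathcal E_s$ satisfies
$$
\mathcal E_s(g_*,h)=\langle\varphi,h\rangle-\langle\varphi-M,h-\mu(h)\rangle=M\mu(h).
$$
Consequently
$$
\mathcal E_s(h)=M+\mathcal E_s(h-g_*)\qquad\text{whenever }h=\chi h\text{ and }\mu(h)=1.\tag{4.2}
$$
This applies to $g=v_n^{\otimes k}$ and to $g'=w_n^{\otimes k}$. Put
$$
\Delta=E-M=\mathcal E_s(g-g_*)\ge0.
$$
Lemma 3.1 gives $\mathcal E_s(g-g')\le C$. Using (4.2) and the triangle inequality, we get
$$
\|g'-1\|_s^2\le M+(\sqrt\Delta+C)^2,\qquad\|g_*\|\le\|g\|+\sqrt\Delta.\tag{4.3}
$$

**Step 2: admissibility.** Let $B=H+\chi+s$ on $\mathbb F_n$, so that $Bf=Qf+s\mu(f)$. We have $\mu(f)^2\le M\langle f,Qf\rangle$ and $|s|M\le1/10$. Hence
$$
\langle f,Bf\rangle\ge\theta\langle f,Qf\rangle\ge\theta\big(\mathcal W(f)+\mu(\chi f^2)\big).\tag{4.4}
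$$
By (2.6), on $\mathbb T_{n+1}$,
$$
\mathcal D_s(f_0+\zeta f_1)=\mathcal D_s(f_0)+\langle f_1,Bf_1\rangle\ge\mathcal W(f_0+\zeta f_1).
$$
So $s$ is admissible at depth $n+1$.

**Step 3: the estimate.** Since $B\varphi=1+sM$, we have $B^{-1}1=\varphi/(1+sM)$. Also
$$
v_{n+1}-1=p(g'-1)-\sqrt{p/q}\;\zeta\,(q+pg').
$$
Using (2.6) and $\langle g',\varphi\rangle=\langle g',g_*\rangle$, we obtain
$$
\hat u_{n+1}(s)=p^2\|g'-1\|_s^2+\frac{pqM}{1+sM}+\frac{2p^2\langle g',g_*\rangle}{1+sM}+\frac{p^3}q\langle g',B^{-1}g'\rangle.
$$
Because $g'=\chi g'$, (4.4) gives $\langle g',B^{-1}g'\rangle\le\|g'\|^2/\theta\le C$. Combining this with (4.3),
$$
\hat u_{n+1}(s)\le p^2E+\frac{pqM}{1+sM}+C\sqrt\Delta+C.
$$
The term $C\sqrt\Delta$ is absorbed when $M$ is replaced by $E$. Indeed,
$$
\frac E{1+sE}-\frac M{1+sM}=\frac{\Delta}{(1+sE)(1+sM)}\ge\frac\Delta2,
$$
while $C\sqrt\Delta\le pq\Delta/2+C'$. Therefore
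$$
\hat u_{n+1}(s)\le p^2E+\frac{pqE}{1+sE}+C=p\Big(E-\frac{qsE^2}{1+sE}\Big)+C.
$$
Multiplying by $k$ proves (4.1). ∎

## 5. Upper bounds

### 5.1 Power-law decay

**Proposition 5.1.** *For all $n$ and all $s,t>0$, we have $\hat u_n(s)\le Cs^{a-1}$ and $u_n(t)\le Ct^{-a}$.*

*Proof.* **Step 1: the slow part of $U_n$ is small.** By Lemma 3.1, for $s>0$,
$$
s\hat u_n(s)\le2s\|b_n-1\|_s^2+2s\|v_n-b_n\|_*^2\le2\sigma+Cs.
$$
Since $2k\sigma=\alpha/6$, there is $\lambda_0=\lambda_0(k)>0$ such that $\lambda_0\hat U_n(\lambda_0)\le\alpha/4$ for all $n$.

Write $U_n(t)=\int e^{-\lambda t}\nu_n(d\lambda)$, and let $V_n(t)$ be the same integral restricted to $[0,\lambda_0]$. Then $V_n$ is CM, and
$$
V_n(0)\le2\lambda_0\hat U_n(\lambda_0)\le\alpha/2,\qquad0\le U_n(t)-V_n(t)\le Ce^{-\lambda_0t}.\tag{5.1}
$$

Put $q_c=1-1/k$, so that $1/2\le q_c\le q$. The polynomial $R(x)=(1+x/k)^k-1-x$ has nonnegative coefficients, and $R(x)\le\frac{q_c}2x^2+x^3$ on $[0,1]$. By (3.2), (5.1) and the uniform boundedness of $U_n$,
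$$
E_n(s)\le\hat U_n(s)+\widehat{R(V_n)}(s)+C_2\qquad(s>0),\tag{5.2}
$$
with $C_2=C_2(k)$.

**Step 2: a supersolution.** Set
$$
s_0=\min\Big\{\frac\alpha4,\ \frac1{30C_2},\ \frac{c_0\alpha^2}{4(C_1+C_2)}\Big\},\qquad\Psi(t)=\alpha\psi(s_0t).
$$
By (2.3), $s\hat\Psi(s)\ge\alpha/2$ for $s\ge s_0$. We prove by induction that
$$
\hat U_n(s)\le\hat\Psi(s)\qquad(0<s\le s_0).\tag{5.3}
$$
For $n=0$ we have $U_0(t)=(kp/q)e^{-t}$. So $\hat U_0(s)\le2\le\alpha/(2s_0)\le\hat\Psi(s)$ for $s\le s_0$.

Assume (5.3) for $n$. Then $\hat V_n\le\hat\Psi$ on $(0,s_0]$. By (5.1), the same holds on $[s_0,\infty)$. Thus $V_n\preceq\Psi$, and (2.1) gives $R(V_n)\preceq R(\Psi)$.

Fix $s\le s_0$. By (5.2),
$$
E_n(s)\le X+C_2,\qquad\text{where }X=\hat\Psi(s)+\tfrac{q_c}2\widehat{\Psi^2}(s)+\widehat{\Psi^3}(s).
$$
In particular $sE_n(s)\le2\alpha+C_2s_0\le1/10$, so Proposition 4.1 applies.

The function $\Theta(x)=x-q_csx^2/(1+sx)$ is nonnegative, increasing and $1$-Lipschitz on $[0,\infty)$. Hence
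$$
\hat U_{n+1}(s)\le\Theta(E_n(s))+C_1\le\Theta(X)+C_1+C_2.
$$
Since $X\ge\hat\Psi(s)$, we have $sX^2/(1+sX)\ge s\hat\Psi^2-s^2\hat\Psi^3$. With $r=s/s_0\le1$, Lemma 2.1 now gives
$$
\begin{aligned}
\Theta(X)-\hat\Psi(s)&\le-\frac{q_c\alpha^2}{s_0}\Big(r\hat\psi(r)^2-\tfrac12\widehat{\psi^2}(r)\Big)+\frac{\alpha^3}{s_0}\Big(\widehat{\psi^3}(r)+r^2\hat\psi(r)^3\Big)\\
&\le-\frac{\alpha^2}{s_0}\Big(\frac{c_0}2-C_0\alpha\Big)\le-\frac{c_0\alpha^2}{4s_0}\le-(C_1+C_2).
\end{aligned}
$$
This proves (5.3) for $n+1$.

For $s\le s_0$, the bound $\hat u_n(s)\le Cs^{a-1}$ follows from (5.3) and (2.3). For $s\ge s_0$ it follows from $u_n\le C$. Finally, $tu_n(t)\le e\,\hat u_n(1/t)$ gives the pointwise bound. ∎

### 5.2 The spectral gap

**Proposition 5.2.** $T_{\rm rel}(\mathbb T_L)\le CN^z$.

*Proof.* Let $0<\gamma\le1/10$. On $\mathbb T_0$ we have $\mathcal D=\operatorname{Var}$ and $\mathcal W=\theta\operatorname{Var}$, so $-\gamma$ is admissible at depth $0$.

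Suppose $-\gamma$ is admissible at depth $n$. Then the spectral measure of $u_n$ is supported in $[\gamma,\infty)$. By Proposition 5.1,
$$
u_n(t)\le e^{-3\gamma t/4}u_n(t/4)\le Ct^{-a}e^{-3\gamma t/4}.
$$
Since $2a<1$, this gives $\int_0^\infty e^{\gamma t}u_n(t)^2dt\le C\gamma^{2a-1}$. Also $(1+u_n)^k-1\le U_n+Cu_n^2$. So (3.2) shows that
$$
x_n:=\gamma E_n(-\gamma)\le\gamma\hat U_n(-\gamma)+C\gamma^{2a}.\tag{5.4}
$$

If moreover $x_n\le1/10$, Proposition 4.1 shows that $-\gamma$ is admissible at depth $n+1$. Thus (5.4) holds at depth $n+1$ as well. Combining it with (4.1), we find $C_3=C_3(k)\ge1$ such that
$$
x_0\le C_3\gamma^{2a},\qquad x_{n+1}\le(1-\varepsilon)x_n+2x_n^2+C_3\gamma^{2a}.\tag{5.5}
$$

Choose $\gamma$ so that $C_3\gamma^{2a}=1/(20N^2)$. Then $\gamma\le1/20$. We claim that, for every $n\le L$, the value $-\gamma$ is admissible at depth $n$ and
$$
x_n\le\frac1{10N^2}\sum_{j=0}^n(1-\varepsilon)^j.
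$$
This holds for $n=0$. For $n\le L$ the right side is at most $1/(10N)$. So the claim at $n$ implies $2x_n^2+C_3\gamma^{2a}\le1/(10N^2)$, and (5.5) gives the claim at $n+1$.

The spectral gap of $\mathbb T_L$ therefore exceeds $\gamma=cN^{-1/a}$. ∎

## 6. Lower bounds

### 6.1 An exact recursion

The *root cluster* is the set of vertices joined to $o$ by a fully occupied path. It is empty if $\eta_o=0$. Let $\mathcal S_n$ be the space of functions on $\mathbb T_n$ that depend only on the root cluster. It contains $1$, $\zeta$ and $\rho$. For $f\in\mathcal S_n$, write $f(\varnothing)$ for its value on $\{\eta_o=0\}$.

Let $H^{\rm cl}$ be the self-adjoint operator on $\mathcal S_n$ whose quadratic form is the restriction of $\mathcal D$. Its spectral gap $\gamma_n^{\rm cl}$ is at least $1/T_{\rm rel}(\mathbb T_n)$. Put
$$
\phi_n(t)=\langle\zeta,e^{-tH^{\rm cl}}\zeta\rangle.
$$
This function is CM with $\phi_n(0)=1$, and for $s>0$
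$$
\hat\phi_n(s)=\sup_{f\in\mathcal S_n}\frac{\langle\zeta,f\rangle^2}{\mathcal D_s(f)}.\tag{6.1}
$$

**Lemma 6.1.** *Let $m_n=(1+\frac pq\phi_n)^k-1$. For $s>0$,*
$$
\frac1{\hat\phi_{n+1}(s)}=s+\frac1{q^{-k}+q\,\hat m_n(s)}.
$$

*Proof.* A function $F\in\mathcal S_n^{\otimes k}$ is constant on $\{\chi=1\}$, with value $F(\varnothing)=\langle\rho^{\otimes k},F\rangle$. The restriction of $\mathcal D$ to $\mathcal S_n^{\otimes k}$ has semigroup $(e^{-tH^{\rm cl}})^{\otimes k}$. Since $\langle\rho,e^{-tH^{\rm cl}}\rho\rangle=1+\frac pq\phi_n(t)$, it follows that
$$
\hat m_n(s)=\sup_{F\in\mathcal S_n^{\otimes k}}\frac{(F(\varnothing)-\mu(F))^2}{\mathcal D_s(F)}.
$$
So the minimum of $\mathcal D_s(F)$ subject to $\mu(F)=1$ and $F(\varnothing)=x$ is $(1-x)^2/\hat m_n(s)$.

Up to additive constants, the elements of $\mathcal S_{n+1}$ are the functions $f=\eta_oF$ with $F\in\mathcal S_n^{\otimes k}$. For these,
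$$
\langle\zeta,f\rangle^2=pq\,\mu(F)^2,\qquad\mathcal D_s(f)=p\,\mathcal D_s(F)+pq\,q^kF(\varnothing)^2+spq\,\mu(F)^2.
$$
Normalising $\mu(F)=1$ in (6.1), we get
$$
\frac1{\hat\phi_{n+1}(s)}=s+\min_x\Big[\frac{(1-x)^2}{q\,\hat m_n(s)}+q^kx^2\Big]=s+\frac1{q\,\hat m_n(s)+q^{-k}}.\qquad∎
$$

Put $y_n(s)=s\hat\phi_n(s)\in(0,1)$ and $J(x)=x/(1-x)$. Lemma 6.1 says that $J(y_{n+1})=s(q^{-k}+q\hat m_n)$. We have $kp=1-\varepsilon$ and
$$
\binom k2\frac{p^2}q=\frac{(1-\varepsilon)^2}{2(1+\varepsilon/(k-1))}\ge\frac{(1-\varepsilon)^3}2.
$$
Keeping the first two terms of the binomial expansion of $m_n$ gives
$$
J(y_{n+1})\ge(1-\varepsilon)^3\Big[s+y_n+\tfrac12s\,\widehat{\phi_n^2}\Big].\tag{6.2}
$$

### 6.2 A subsolution

**Proposition 6.2.** *Let $s_*=(96/(\alpha N))^z$. Then $\hat\phi_L(s)\ge\frac\alpha4s^{a-1}$ for $s_*\le s\le1$.*

*Proof.* Let $\Phi=\alpha\psi$ and $y(s)=s\hat\Phi(s)\le\alpha$. Since $J(y)\le y+y^2+2y^3$, (2.5) gives, for all $s>0$,
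$$
J(y)-y-\tfrac12s\widehat{\Phi^2}\le(\alpha^2+2\alpha^3)C_0\,s\le s.\tag{6.3}
$$

**Claim.** Let $\delta\in(0,1]$ with $\delta\ge24\varepsilon$, and put $\delta'=\delta-\delta^2/8$. If $y_n\ge y-\delta$ on $(0,\infty)$, then $y_{n+1}\ge y-\delta'$ on $(0,\infty)$.

The hypothesis says that $\Phi\preceq\phi_n+\delta$. Applying (2.1) twice,
$$
\Phi^2\preceq\Phi\phi_n+\delta\Phi\preceq\phi_n^2+\delta\phi_n+\delta\Phi.
$$
By this and (6.3), the bracket in (6.2) is at least
$$
s+\tfrac12s\widehat{\Phi^2}+\big(1-\tfrac\delta2\big)(y-\delta)-\tfrac\delta2y\ \ge\ Z:=J(y)-\delta-\delta y+\tfrac12\delta^2.
$$
The bracket is also nonnegative, and $Z\le J(y)\le2y$. Hence
$$
J(y_{n+1})\ge(1-3\varepsilon)\max(Z,0)\ge Z-6\varepsilon y.
$$

Fix $s$ with $y(s)>\delta'$, since otherwise there is nothing to prove. The function $J(x)-x-x^2$ is increasing on $[0,1)$, so
$$
J(y)-J(y-\delta')\ge\delta'+2y\delta'-\delta'^2.
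$$
Therefore
$$
J(y_{n+1})-J(y-\delta')\ge\tfrac12\delta^2-(\delta-\delta')-\delta'^2+y\,(2\delta'-\delta-6\varepsilon).
$$
The coefficient of $y$ is at least $\delta/2$. Replacing $y$ by $\delta'$, we bound the right side from below by
$$
\tfrac12\delta^2-(\delta-\delta')(1+\delta')-6\varepsilon\delta'\ge\tfrac12\delta^2-\tfrac14\delta^2-\tfrac14\delta^2=0.
$$
Since $J$ is increasing, the claim follows.

Now let $\delta_n=\max\{8/(n+8),\,24\varepsilon\}$. The inequality $y_n\ge y-\delta_n$ is trivial when $\delta_n\ge1$, and in particular when $n=0$. Since $\delta_n-\delta_n^2/8\le\delta_{n+1}$, the claim gives it for all $n$ by induction.

We have $\delta_L\le24/N$. So for $s_*\le s\le1$, (2.3) gives
$$
s\hat\phi_L(s)\ge\frac\alpha2s^a-\frac{24}N\ge\frac\alpha4s^a.\qquad∎
$$

**Proposition 6.3.** $\gamma_L^{\rm cl}\le CN^{-z}$. *Consequently, $T_{\rm rel}(\mathbb T_L)\ge cN^z$.*

*Proof.* If $s_*>1$, then $N\le C$, and it suffices to note that $\gamma_L^{\rm cl}\le\mathcal D(\zeta)\le1$. Assume $s_*\le1$.

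The function $v_L$ has mean one and is supported on $\{\eta_o=0\}$. So for $f\in\mathcal S_L$,
$$
\langle v_L-1,f\rangle=f(\varnothing)-\mu(f)=-\sqrt{p/q}\,\langle\zeta,f\rangle.
$$
By (6.1) and Proposition 5.1, $\hat\phi_L(s)\le(q/p)\hat u_L(s)\le Cs^{a-1}$ for all $s>0$.

The spectral measure of $\phi_L$ is supported on $\lambda\ge\gamma_L^{\rm cl}$, where $1/(\lambda+s_*)\le2/(\lambda+\gamma_L^{\rm cl})$. Therefore
$$
\tfrac\alpha4s_*^{a-1}\le\hat\phi_L(s_*)\le2\hat\phi_L(\gamma_L^{\rm cl})\le C(\gamma_L^{\rm cl})^{a-1}.
$$
Since $a<1$, this gives $\gamma_L^{\rm cl}\le Cs_*$. ∎

## 7. Proof of Theorem 1

**Part 1** is Propositions 5.2 and 6.3.

**Part 2.** Let $0<s\le1$. By (2.6), (2.9), (3.2) and Proposition 5.1,
$$
\hat A_{n+1}(s)=\langle1,(H+\chi+s)^{-1}1\rangle\le E_n(s)\le C+C\hat u_n(s)\le Cs^{a-1}.
$$
The same final bound holds for $A_0(t)=e^{-t}$. In the other direction, (6.1) gives $\hat A_L(s)=\|\zeta\|_s^2\ge\hat\phi_L(s)$. Jensen's inequality also gives $A_L(t)\ge e^{-t\mathcal D(\zeta)}\ge e^{-t}$.

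Proposition 6.2 and Lemma 2.2 now show that
$$
A_L(t)\le C(1+t)^{-a}\quad(t\ge0),\qquad A_L(t)\ge c(1+t)^{-a}\quad(0\le t\le t_1:=cN^z).
$$
The stated upper bound follows from Part 1 and $A_L(t)\le e^{-t/(2T_{\rm rel})}A_L(t/2)$.

For the lower bound, note that $A_L(t_1)/A_L(t_1/2)\ge c$. A CM function is log-convex, so $A_L(t)\ge A_L(t_1)e^{-C(t-t_1)/t_1}$ for $t\ge t_1$. This proves Part 2.

**Part 3.** The passage from relaxation times to mixing times is [1, Theorem 3], which builds on [2, 6]. We give the short arguments to make the uniformity in $p$ clear.

The marginal on $\mathbb F_n$ of the chain on $\mathbb T_{n+1}$ consists of $k$ independent copies of the chain on $\mathbb T_n$. The conditional density of the root spin is at most $1/p$. So at time $t=T_2(\mathbb T_n)$, every starting state on $\mathbb T_{n+1}$ has $\|h_t^\eta\|^2\le2^k/p$. The spectral gap then gives
$$
T_2(\mathbb T_{n+1})\le T_2(\mathbb T_n)+CT_{\rm rel}(\mathbb T_{n+1}).
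$$
Summing over $n$ yields $T_1(\mathbb T_L)\le T_2(\mathbb T_L)\le C(L+1)N^z$.

For the lower bound, let $n=\lfloor L/2\rfloor$ and $T=T_{\rm rel}(\mathbb T_n)\asymp N^z$. The $r=k^{L-n}$ bottom subtrees of depth $n$ evolve independently. Take an eigenfunction $f$ of $H$ on $\mathbb T_n$ with eigenvalue $1/T$ and $\max f=\|f\|_\infty=1$. Start each subtree at a maximiser of $f$.

The sum of the $r$ copies of $f$ has mean $re^{-t/T}$ at time $t$, and mean $0$ under $\mu$. In both cases its variance is at most $r$. By Chebyshev's inequality, the total variation distance at time $t$ is at least $1-8e^{2t/T}/r$. So for $L\ge10$,
$$
T_1(\mathbb T_L)\ge\tfrac12T\log(r/16)\ge c(L+1)N^z.
$$
For $L<10$, a single copy of $f$ gives $\|h^\eta_t-1\|_{L^1}\ge e^{-t/T}$, so $T_1\ge T\log4$. ∎

## 8. Proof of Theorem 2

Let $\mathcal D^\circ$ be the Dirichlet form of FA-$k$f. Deleting an edge $\{o,o'\}$ splits the $(k+1)$-regular tree into two copies of $\mathbb T_\infty$.

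**Relaxation time.** The oriented constraint in each copy implies the unoriented one, a comparison also used in [2]. So $\mathcal D^\circ$ dominates the form of two independent oriented models. By Theorem 1, the relaxation time is at most $C\varepsilon^{-z}$.

For the converse, take $f\in\mathcal S_L$ with $f(\varnothing)=0$, and consider $f\otimes f$ on the two copies. Suppose that flipping a vertex $x$ in the first copy changes $f\otimes f$. Then $o'$ and all strict ancestors of $x$ are occupied. So the one neighbour of $x$ that is not a child is occupied, and the unoriented constraint at $x$ requires all its children to be empty. The same holds in the second copy. Hence
$$
\mathcal D^\circ(f\otimes f)\le2\|f\|^2\,\mathcal D(f).\tag{8.1}
$$
The support of $f\otimes f$ has measure at most $p^2$, so $\operatorname{Var}(f\otimes f)\ge(1-p^2)\|f\|^4$.

Now let $L\ge1/\varepsilon$. Let $f$ be an eigenfunction of $H^{\rm cl}$ with eigenvalue $\gamma_L^{\rm cl}$, shifted by a constant so that $f(\varnothing)=0$. Then $\mathcal D(f)\le\gamma_L^{\rm cl}\|f\|^2$. By (8.1) and Proposition 6.3, the unoriented spectral gap is at most $C\varepsilon^z$.

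**Persistence.** Let $p=p_c$ and $0<s\le1$. The resolvent of the process killed on $\{\eta_o=0\}$ gives
$$
\hat P(s)=\sup_h\frac{\mu(h)^2}{s\|h\|^2+\mathcal D^\circ(h)},\tag{8.2}
$$
where $h$ ranges over local functions vanishing on $\{\eta_o=0\}$. By Lemma 2.2, it suffices to prove that $\hat P(s)\asymp s^{2a-1}$.

*Lower bound.* Choose $L$ so large that $s_*\le s$. Let $f\in\mathcal S_L$ attain the supremum in (6.1), with $f(\varnothing)=0$. Then $\langle\zeta,f\rangle=\sqrt{q/p}\,\mu(f)$ and $\operatorname{Var}f\ge q\|f\|^2$. So, with $D=s\|f\|^2+\mathcal D(f)$, Proposition 6.2 gives
$$
\mu(f)^2/D\ge p\,\hat\phi_L(s)\ge cs^{a-1}.
$$
For $h=f\otimes f$, (8.1) bounds the denominator in (8.2) by $2\|f\|^2D\le2D^2/s$. Therefore
$$
\hat P(s)\ge\frac s2\Big(\frac{\mu(f)^2}D\Big)^2\ge cs^{2a-1}.
$$

*Upper bound.* Orient the tree away from $o$. Write $h=\eta_oF$, where $F$ is a local function on the $k+1$ subtrees below $o$. Choose $n$ so that $F$ depends only on spins at depth less than $n$ in these subtrees. We regard $F$ as a function on $k+1$ copies of $\mathbb T_n$.

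Let $\chi'$ be the indicator that at least $k$ of their roots are empty. Comparing constraints as before,
$$
s\|h\|^2+\mathcal D^\circ(h)\ge pq\big(\mathcal D_s(F)+\mu(\chi'F^2)\big).\tag{8.3}
$$
Let $v^{(0)},\dots,v^{(k)}$ be the copies of $v_n$ on these trees, and put
$$
g=\sum_{i=0}^k\prod_{j\ne i}v^{(j)}-k\prod_{j=0}^kv^{(j)}=\sum_{S\subseteq\{0,\dots,k\}}(1-|S|)\prod_{j\in S}\big(v^{(j)}-1\big).
$$
The first expression shows that $g=\chi'g$, $\mu(g)=1$ and $\|g\|\le C$. In the second expression the terms with $|S|=1$ vanish. So Proposition 5.1 gives
$$
\langle g,e^{-tH}g\rangle-1=\sum_{j=2}^{k+1}\binom{k+1}j(j-1)^2u_n(t)^j\le Cu_n(t)^2\le Ct^{-2a}.
$$
Since $2a<1$, it follows that $\mathcal E_s(g)\le Cs^{2a-1}$. Now (2.9), (8.2) and (8.3) give $\hat P(s)\le Cs^{2a-1}$. ∎
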